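\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{claim}{Claim}

\def\eps{\varepsilon}
\def\phi{\varphi}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\J{{\mathcal J}}
\def\A{{\mathcal A}}
\def\F{{\mathcal F}}
\def\PC{{\mathcal P}}
\def\sm{\setminus}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Real Feigenbaum maps with Julia sets of positive area}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F35; Secondary 37F25, 37F10, 37E05}

\begin{abstract}
For every sufficiently large even $\ell$ we find a real parameter $c$ such
that $z^\ell+c$ is infinitely renormalisable with stationary combinatorics
and its Julia set has positive area. So the `black hole' case of the
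Avila--Lyubich trichotomy occurs among real maps. In fact there is an
infinite set of real renormalisation types, every sequence of which gives
positive area.
\end{abstract}

\maketitle

\section{Introduction}

Whether a nowhere dense Julia set carries area is a basic question in the
measure theory of complex maps. We study it for the polynomials
$f_c(z)=z^\ell+c$, where $\ell$ is even and $c$ is \emph{real}. Such a map
is a \emph{Feigenbaum map} if it is infinitely renormalisable with periodic
combinatorics. The combinatorics is \emph{stationary} if the period is one.

Bruin and Todd \cite{BT} proved that real Feigenbaum and Fibonacci--like
maps of large critical order have no invariant probability which is
absolutely continuous with respect to a conformal measure, except possibly
on the postcritical set. Their paper leaves open what these conformal
measures are, and in particular whether area on the Julia set $\J$ can be
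one of them. Avila and Lyubich \cite{AL1} divided Feigenbaum maps into three
classes: \emph{lean} ($\J$ has Hausdorff dimension less than two),
\emph{balanced} (dimension two but zero area) and \emph{black holes}
(positive area).

Quadratic Julia sets of positive area were first constructed by Buff and
Ch\'eritat \cite{BC}, and quadratic black holes by Avila and Lyubich
\cite{AL2}. Both constructions perturb Siegel discs, which $f_c$ does not
have for real $c$. The real Feigenbaum maps for which the question has been
decided are lean. They include quadratic maps close to the Chebyshev map
\cite{AL1} and the quadratic period doubling map \cite{DS}.

Large critical order has long been the natural place to look for a real
black hole. On the interval it produces wild attractors \cite{BKNS}, and it
allows the dimension of $\J$ to be close to two \cite{LZ}. Nowicki and van
Strien \cite{NS} announced positive area for Fibonacci maps of large order,
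but Buff found a gap in their argument. The area is zero for the Fibonacci
maps of order two \cite{L} and four \cite{Z}. For period doubling, Levin
and \'Swi\c{a}tek \cite{LS} showed that the area is positive exactly when a
certain drift is positive, and that this drift has a finite limit as
$\ell\to\infty$. So large order by itself does not force the answer.

\begin{theorem}\label{thm:main}
For every sufficiently large even $\ell$ there is $c\in\R$ such that
$z^\ell+c$ is a Feigenbaum map with stationary combinatorics and its Julia
set has positive area.
\end{theorem}

This is the case of a constant sequence in the following theorem, which is
proved in Section~\ref{sec:proofs}.

\begin{theorem}\label{thm:all}
For every sufficiently large even $\ell$ there is an infinite set
$\mathcal M$ of primitive real renormalisation types with the following
property. Every sequence in $\mathcal M$ is the sequence of renormalisation
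types of $f_c$ for some $c\in\R$, and for this parameter
$\area(\J(f_c))>0$.
\end{theorem}

The orders and periods we need are enormous. We do not decide the question
for period doubling, for Fibonacci maps, or for real quadratic maps.

As in \cite{BKNS,NS}, we think of the distance from an orbit to the critical
point as a random walk. Instead of computing the drift for given
combinatorics, we design the combinatorics so as to prescribe the jumps. At
scale $1/\ell$, a passage near the critical point acts as an exponential
map. Within a very thin annulus there is room for many such passages, and
the critical orbit can be steered so that they realise a chosen composition
of real exponentials. We choose one which approximates an explicit function
$H_0$ for which $\log|H_0|$ has negative mean. This gives a small drift
towards $0$, over as many scales as we like. We then let the map renormalise
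and apply a version of the black hole criterion of \cite{AL1}. Since we need
that criterion in high degree and with uniform constants, we prove it here.

Section~\ref{sec:prelims} collects standard facts. In
Section~\ref{sec:criterion} we give conditions on a single renormalisation
which imply positive area. The maps are constructed in
Section~\ref{sec:construction}, and the drift is estimated in
Section~\ref{sec:drift}. Section~\ref{sec:proofs} contains the proofs of the
theorems and a consequence for conformal measures. Two technical lemmas, on
$H_0$ and on the choice of parameters, are proved in the appendices.

We write $x\lesssim y$ or $x=O(y)$ if $|x|\le Cy$ for an absolute constant
$C$, and $x\approx y$ if $x\lesssim y\lesssim x$. Constants $C_\ell$ may
depend on $\ell$ but on nothing else. The symbol $o(1)$ refers to
$\ell\to\infty$, and $\ell$ is always large and even.

\section{Preliminaries}\label{sec:prelims}

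We use the following scales. Put $\theta=\log\log\ell$ and
\begin{gather*}
K=\theta^5,\quad R=e^K,\quad s=\theta^{-6},\quad Q=\theta^{20},\quad
L=Q^{C_0},\\
M=(\log\ell)^{1/10},\quad m=\lceil(\log\ell)^2\rceil,\quad B=(\log\ell)^3.
\end{gather*}
The absolute constant $C_0$ is fixed after Lemma~\ref{lem:model}. Note that
$R^s\to1$, $L=o(M)$ and $e^L=\ell^{o(1)}$.

A real map $f_c$ is \emph{renormalisable} with period $n>1$ if there is an
interval $[-\beta,\beta]$, whose first $n-1$ images avoid its interior, on
which $f_c^n$ is a unimodal self-map. The \emph{type} is the itinerary of
$f_c(0),\dots,f_c^{n-1}(0)$. We call the type \emph{primitive} if these
intervals are disjoint and there is no renormalisation of smaller period.
The kneading sequence of $f_c$ is the $*$--product of the type with the
kneading sequence of the renormalisation. A $C^1$ family of unimodal maps
realises every admissible kneading sequence between those of its endpoints,
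see \cite{CE}. An infinitely renormalisable kneading sequence is realised by
only one real $f_c$, see \cite{KSS}.

We need two properties of a $2$--quasiconformal homeomorphism $h$ of $\C$,
see \cite{AIM}. First, it is quasisymmetric, and if $h(0)=0$ then
\begin{equation}\label{eq:qs}
|\zeta/\zeta'|^{1/2}\lesssim|h(\zeta)/h(\zeta')|\lesssim|\zeta/\zeta'|^2
\quad\text{for }|\zeta|\ge|\zeta'|>0 .
\end{equation}
Second, both $h$ and $h^{-1}$ send a set of small relative area in a disc to
a set of small relative area in the image of that disc, uniformly in $h$.

The \emph{logarithmic coordinate} is $w=\ell\log z$, and \emph{logarithmic
distance} is Euclidean distance in this coordinate. Let $f=f_c$ and
$f^n(z)\ne0$. The \emph{Koebe radius} $Y(z,n)$ is the supremum of those
$Y\le\ell/2$ for which the logarithmic disc of radius $Y$ about $f^n(z)$
pulls back univalently to $z$. For $z\neq 0$, the derivative of $f^n$ in
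logarithmic coordinates has modulus $D(z,n)=|zDf^n(z)/f^n(z)|$. The next
lemma is the usual expansion estimate in logarithmic coordinates, cf.\
\cite{EL}.

\begin{lemma}\label{lem:thin}
If $f$ is injective on a simply connected domain $V$, then logarithmic
distance in $V$ is at most a constant times hyperbolic distance.
Consequently, for $n,n'\ge1$,
\begin{equation}\label{eq:compose}
D(z,n)\gtrsim Y(z,n),\qquad
Y(z,n+n')\gtrsim\min\{1,Y(z,n)\}\,Y(f^n(z),n').
\end{equation}
\end{lemma}

\begin{proof}
We have $0\notin V$, and a branch of $\ell\log V$ is disjoint from its
translate by $2\pi i$. So it contains no disc of radius larger than $\pi$,
and Koebe's quarter theorem gives the first statement. In particular, for
$t\le1/2$ the pullback of the disc of radius $tY(z,n)$ has logarithmic
diameter $O(t)$. This gives \eqref{eq:compose}.
\end{proof}

\section{Conditions which imply positive area}\label{sec:criterion}

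Suppose that $f=f_c$ is renormalisable with period $n$ on
$[-\beta,\beta]$. Write $B_r=\{|z|<r\}$, and let $D(t)$ be the disc about
$0$ of radius $\beta e^{tm/\ell}$. Let $E$ be the set of points whose orbits
tend to $\infty$ and never meet $D(1/10)$. We call $c$ \emph{$\eps$--good}
if $\beta\le\eps$ and the following hold.
\begin{itemize}
\item[(G1)] $f^n(z)=Z(z^\ell)$, where $Z$ maps a neighbourhood of
$[0,\beta^\ell]$ univalently onto $B_{R^{9/10}\beta}$. Moreover $f^n(0)$ and
$f^n(\beta)=\pm\beta$ have opposite signs.
\item[(G2)] $f^i([-\beta,\beta])\cap D(10)=\emptyset$ for $0<i<n$.
\item[(G3)] Some iterate of $f$ has a real univalent inverse branch $\psi$
on $B_{R^{9/10}\beta}$ with $|\psi'(0)|\ge\ell^{-2}$ and
$10m\le\ell\log(|\psi(0)|/\beta)\le(\log\ell)^4$.
\item[(G4)] $\area(E\cap B_r)\le3\pi r^{2+s}$ for all $r>0$, and
$\area(f^{-1}(E)\cap D(10))\le\eps\beta^2$.
\end{itemize}
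In the language of \cite{AL1,AL2}, condition (G4) says that the landing
probability is definite while the escape probability is small.

\begin{proposition}\label{prop:criterion}
There is $\eps=\eps(\ell)>0$ with the following property. Let
$c_0,c_1,\dots$ be $\eps$--good, and suppose that $f_{c_{j+1}}$ has the
kneading sequence of the renormalisation of $f_{c_j}$ for every $j$. Then
$\area(\J(f_{c_0}))>0$.
\end{proposition}

\begin{proof}
Let $f=f_{c_0}$. Let $f^{p_j}$ on $[-\beta_j,\beta_j]$ be its successive
renormalisations, where $p_0=1$, and let $\PC\subset\R$ be the closure of
its critical orbit. Write $D_j(t)$ for the disc about $0$ of radius
$\beta_je^{tm/\ell}$, and $U_j=\{|z|^\ell\le100\beta_j^\ell\}$. We say that a
point is \emph{almost real} if its logarithmic distance to $\R$ is $O(1)$.

\smallskip
\emph{Step 1: straightening.} We show by induction that
$f^{p_j}(z)=Z_j(z^\ell)$ with $Z_j^{-1}$ univalent on $B_{R^{1/3}\beta_j}$.
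This is trivial for $j=0$. Suppose that it holds for $j$. After rescaling by
$\pm\beta_j$, the map $f^{p_j}$ becomes $v+(1-v)\phi(z^\ell)$, where
$-1\le v\le0$ and $\phi$ fixes $0$ and $1$. By the Koebe Lemma, $\phi$ is
within $o(1)$ of the identity on $B_{300}$.

Interpolate between $\phi$ on $B_{100}$ and the identity outside $B_{200}$.
This gives a $2$--quasiregular map of $\C$, and each of its orbits passes at
most once through the region where it is not holomorphic. As in \cite{DH},
it is conjugate to a polynomial by a $2$--quasiconformal map. The conjugacy
can be chosen to fix $0$ and to commute with complex conjugation and with
rotation by $2\pi/\ell$. The polynomial is then real, and by uniqueness it
is $f_{c_j}$.

So we have a $2$--quasiconformal map $h_j$ with
$h_j\circ f^{p_j}=f_{c_j}\circ h_j$ on $U_j$. Points outside $h_j(U_j)$ stay
outside it and escape under $f_{c_j}$. As $h_j$ descends to the
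$z^\ell$--plane, \eqref{eq:qs} shows that it distorts differences of
$\ell\log|z|$ by at most a factor $2$ and an additive constant. In
particular, for the discs $D(t)$ of $f_{c_j}$,
\begin{equation}\label{eq:discs}
D(t/3)\subset h_j(D_{j+1}(t))\subset D(3t)\quad\text{for }t\ge1/10.
\end{equation}
Pulling back (G1) by $h_j$ completes the induction.

By \eqref{eq:discs}, (G2) and induction, the critical orbit meets $D_j(3)$
only at multiples of $p_j$. Hence
\begin{equation}\label{eq:unbranched}
\PC\cap D_j(3)\subset[-\beta_j,\beta_j].
\end{equation}
For $0<i<p_j$ the set $f^i(U_j)$ contains $f^i(0)$ and has bounded
hyperbolic diameter in a univalent pullback of $B_{R^{1/3}\beta_j}$. By
Lemma~\ref{lem:thin}, its points are almost real.

\smallskip
\emph{Step 2: landing and escaping sets.} Let $j\ge1$. Pulling back (G3) by
$h_{j-1}$ gives a real univalent inverse branch $\psi_j$ of an iterate of
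$f$, defined on $B_{R^{1/3}\beta_j}$, with $|\psi_j'(0)|\ge1/C_\ell$. The
set $\psi_j(U_j)$ lies in $B_{2\beta_j}\sm D_j(3)$. Its points, and their
iterates before they arrive in $U_j$, are almost real by
Lemma~\ref{lem:thin}.

Let $E_j$ be the set $E$ of $f_{c_j}$, and let $r=6^{-1/s}$. By (G4), $E_j$
occupies at most half of $B_r$. Define
\[
S_j=e^{2\pi iq/\ell}\,\psi_j\big(h_j^{-1}(B_r\sm E_j)\big),
\]
where the integer $q$ is chosen so that $S_j$ is near the positive imaginary
axis. Then $\area(S_j)\ge\beta_j^2/C_\ell$.

The rotation does not change the image under $f$. So an orbit starting in
$S_j$ passes through almost real points to $h_j^{-1}(B_r\sm E_j)$. Its
$f^{p_j}$--orbit then stays in $U_j$, either forever or until it enters
$D_{j+1}(1/3)$. Points of $S_j$ are neither in $U_j$ nor almost real.
Therefore
\begin{equation}\label{eq:between}
\text{between two visits to $S_j$, an orbit visits $D_{j+1}(1/3)$.}
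\end{equation}

Let $\Xi_j$ be the set of points in $D_j(1)$ which never return to
$D_j(1)$, and put $\xi_j=\area(\Xi_j)/\beta_j^2$. Within distance
$\beta_j/\ell$ of $[-\beta_j,\beta_j]$ we have $|Df^{p_j}|\lesssim\ell$. So
$\Xi_j$ stays at distance at least $\ell^{-2}\beta_j$ from this interval.
Clearly it also avoids $B_{\beta_j/2}$.

Let $\Omega_j$ be the upper half plane $\HH$ together with the two open
discs whose diameters are $\pm(\beta_j,\beta_je^{2m/\ell})$. This domain is
simply connected and misses $\PC$ by \eqref{eq:unbranched}. So all inverse
branches are univalent on it. The set $S_j\cup(\Xi_j\cap\HH)$ has hyperbolic
diameter $O(\log\ell)$ in $\Omega_j$, as one sees by first moving vertically
upwards.

\smallskip
\emph{Step 3: last visits.} Call an inverse branch $g$ of $f^n$ on
$\Omega_j$, $n\ge0$, \emph{admissible} if it has a \emph{witness}: a point
$z\in g(\Xi_j\cap\HH)$ with $f^i(z)\notin D_{j+1}(1)$ for $0<i<n$. Let
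$y\in g(S_j)$. By Lemma~\ref{lem:thin}, for $0\le i<n$ the logarithmic
distance between $f^i(y)$ and $f^i(z)$ is $O(\log\ell)=o(m)$. Hence
$f^i(y)\notin D_{j+1}(1/3)$ for $0<i\le n$.

It follows from \eqref{eq:between} that the sets $g(S_j)$, for $g$
admissible, are pairwise disjoint. So by the Koebe Lemma, every family
$\mathcal G$ of admissible branches satisfies
\begin{equation}\label{eq:lastvisit}
\sum_{g\in\mathcal G}\area(g(\Xi_j\cap\HH))\le
C_\ell\,\xi_j\,\area\Big(\bigcup_{g\in\mathcal G}g(S_j)\Big).
\end{equation}
The lower half plane is symmetric, and the preimages of $\R$ have zero area.
From now on we keep only the escaping points in each $\Xi_j$, and define
$\xi_j$ and admissibility accordingly. This affects nothing above.

Let $z\in\Xi_{j+1}$. Its last visit to $D_j(1)$ occurs at a time $n\ge1$ and
lies in $\Xi_j$. Suppose that it lies in $\HH$. Then $z$ is a witness for
some $g$. A point $y\in g(S_j)$ lies in $D_{j+1}(2)$ and avoids
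$D_{j+1}(1/3)$ at times $1,\dots,n$. Since $f^n(y)\in S_j$, its
$f^{p_j}$--orbit has left $U_j$ by time $n$. So $h_j(y)$ belongs to
$f_{c_j}^{-1}(E_j)\cap D(10)$.

By (G4), all such $y$ together have area at most $\eps'\beta_{j+1}^2$, where
$\eps'\to0$ as $\eps\to0$. Now \eqref{eq:lastvisit} gives
$\xi_{j+1}\le C_\ell\eps'\xi_j$. We choose $\eps$ so that
$\xi_{j+1}\le\xi_j/2$.

Finally let $z\in D_J(1)$ be any escaping point. There is a largest $j\ge J$
such that its orbit meets $D_j(1)$. Up to symmetry, the last such visit makes
$z$ a witness for a branch $g$ with $g(S_j)\subset B_{2\beta_J}$. By
\eqref{eq:lastvisit}, the escaping points of $D_J(1)$ have area at most
$C_\ell\beta_J^2\sum_{j\ge J}\xi_j$. For large $J$ this is less than
$\area(D_J(1))$. So the filled Julia set has positive area. It equals $\J$,
because all cycles of an infinitely renormalisable unicritical polynomial
are repelling.
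\end{proof}

\section{Construction of the maps}\label{sec:construction}

In this section and the next we prove the following.

\begin{proposition}\label{prop:good}
For every $\eps>0$ there is an interval of $\eps$--good parameters, all of
the same primitive type. Denote the side of the critical value by $+$. The
kneading sequences of these maps begin with $+--$. Every admissible
infinitely renormalisable sequence beginning with $+--$ is the kneading
sequence of one of their renormalisations.
\end{proposition}

\subsection{The model}

The next lemma, proved in Appendix A, describes the jumps which we want
orbits to make. Let
\[
\Omega=\{\zeta\ne0:\ |\zeta|\le e^Q,\ |\arg\zeta|\le\pi-1/Q,\
|1+\re\zeta|\ge1/Q\}\cup\{0\}.
\]

\begin{lemma}\label{lem:model}
There is a real function $H_0$, independent of $\ell$ and meromorphic on the
sphere minus a vertical segment through $-1$, such that $H_0(0)=1$,
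$H_0'(0)<0$ and $H_0(\infty)=-1$. The function
$\max\{1,|H_0|\}\,\big|\log|H_0|\big|$ is locally integrable on $\C$, and
\[
I_0:=\int_\C\log|H_0(\zeta)|\,\frac{dA(\zeta)}{|\zeta|^2}<0 .
\]
Moreover there are an absolute constant $C_1$ and real maps
$e_j(w)=a_j+b_je^w$, for $1\le j\le T$ with $T\le Q^{C_1}$, such that
$H(\zeta)=e_T\circ\dots\circ e_2(b_1\zeta)$ satisfies the following.
\begin{itemize}
\item[(a)] $a_1=0$ and $\log|b_1|=-Q+O(\log Q)$. For $1<j<T$ we have
$a_j=O(1)$ and $|b_j|\approx1$. Also $1\le|a_T|,|b_T|\le Q^{C_1}$.
\item[(b)] For $\zeta\in\Omega$ we have $|H(\zeta)-H_0(\zeta)|\le Q^{-10}$,
and the arguments of $e_2,\dots,e_T$ in this composition are $O(1)$.
\item[(c)] The numbers $s_j=e_T\circ\dots\circ e_{j+1}(a_j)$, where
$s_T=a_T$, satisfy $1-Q^{-10}\le|s_j|\le Q^{C_1}$. The arguments of
$e_{j+1},\dots,e_T$ in this composition are $O(1)$.
\end{itemize}
\end{lemma}

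By (b), $s_1=H(0)=1+O(Q^{-10})$. We fix $C_0=C_1+2$, so that $T$, $K$ and
$Q$ are all $o(L)$.

\subsection{Stages and routes}

Put $P=\ell e^{-10L}$. A \emph{stage} $k$ consists of a time $n_k$, non-zero
real numbers $x_k$ and $\sigma_k$, and a real holomorphic map
$\gamma_k:B_P\to\C$, subject to the following condition. Write
$\omega_k(z)=z^\ell/\sigma_k$. For $c=\gamma_k(\lambda)$ and
$|\lambda|,|\omega_k(z)|<P$ we require
\[
f_c^{n_k}(z)=x_k\exp\big(F_k(\lambda,\omega_k(z))/\ell\big),
\]
where $F_k$ is holomorphic, $F_k(\lambda,0)=\lambda$,
$\partial_\omega F_k(0,0)=1$ and $|F_k|\le3P$. By the Schwarz Lemma,
\begin{equation}\label{eq:F}
F_k(\lambda,\omega)=\lambda+\omega\big(1+O((|\lambda|+|\omega|)/P)\big).
\end{equation}
We put $\Delta_k=\gamma_k(B_1)$ and $r_k=|\sigma_k|^{1/\ell}$. So for
$c\in\Delta_k$, the critical orbit is near $x_k$ at time $n_k$, and the disc
of radius $r_k$ has followed it there.

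A \emph{route} from stage $k$ is an iterate $f^\nu$ whose \emph{landing
point} $y=f^\nu_{\gamma_k(0)}(x_k)$ is non-zero, and such that
$\Psi(\lambda,w)=f^\nu_{\gamma_k(\lambda)}(x_ke^{w/\ell})/y$ satisfies
\begin{equation}\label{eq:route}
|\Psi|\le e^L,\qquad|\partial_w\Psi(0,0)|\ge e^{-L},\qquad
|\Psi(\lambda,w)-\Psi(0,w)|\le\ell^{-1/2}
\end{equation}
for $|\lambda|<1$ and $|w|<e^{-L}$. The next lemma is proved in Appendix B.

\begin{lemma}\label{lem:step}
Given a route from stage $k$ and any real $x$ with $|x/y-1|\le\ell^{-1/3}$,
there is a stage $k+1$ with $n_{k+1}=n_k+\nu$, $x_{k+1}=x$ and
\[
\Lambda_k:=\sigma_k/\sigma_{k+1}=\ell\,\partial_w\Psi(0,0)(1+o(1)),\qquad
\tfrac12\ell e^{-L}\le|\Lambda_k|\le2\ell e^{2L}.
\]
Moreover $\gamma_{k+1}=\gamma_k\circ\chi$, where $\chi(B_1)$ lies in
$B_{\ell^{-1/4}}$ and has diameter at most $\ell^{-1+o(1)}$.
\end{lemma}

In particular the sets $\Delta_k$ are nested. A holomorphic function of $c$
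which is bounded by $\ell^{o(1)}$ on $\Delta_k$ varies by at most
$\ell^{-2/3}$ over $\Delta_{k+1}$. After the initial stages, each route will
be made of maps constructed at least $m$ stages earlier. So the third
condition in \eqref{eq:route} will be automatic. For the same reason we may
choose $x_k$ using any real parameter in $\Delta_{k-1}$, at the cost of a
relative error $O(\ell^{-2/3})$ in the next landing point.

\subsection{Windows}

Let $\kappa=10^{-3}$. A \emph{window} of radius $\rho>0$ is an iterate
$f^\nu$ such that, for all parameters still under consideration,
\begin{equation}\label{eq:window}
\Big|\frac{f_c^\nu(\rho e^{w/\ell})}{A\rho}-w\Big|\le\frac\kappa{100}
\quad\text{for }|w|<\kappa,
\end{equation}
where $A$ is real and $R/2\le|A|\le R^{10}$. We call $w$ the \emph{local
coordinate} of the points $\pm\rho e^{w/\ell}$. For $|w|\le\kappa/2$ the
fraction in \eqref{eq:window} has derivative within $1/50$ of $1$, so it is
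univalent there.

Given a real \emph{target} $y$ with $R^{-2}\rho\le|y|\le2R^{3/4}\rho$, there
is a real $w$ with $|w|\le\kappa/50$ which is mapped to $y$. If
$x_k=\pm\rho e^{w/\ell}$ for this $w$, then $f^\nu$ is a route from stage
$k$. We then call $k$ a \emph{window stage}, \emph{aimed} at $y$. Replacing
$y$ by $-y$ reverses the sign of $\Lambda_k$, and makes no difference to the
next route because $f$ is even. \emph{So after a window stage $k$ we can
prescribe the sign of $\sigma_{k+1}$.}

\begin{lemma}\label{lem:window}
Let $k$ be a window stage, let $c\in\Delta_{k+1}$, and regard $f_c^{n_{k+1}}$
as a function $Z$ of $\omega_k$.
\begin{itemize}
\item[(a)] On $|\omega_k|\le3\kappa/8$ the map $Z$ is univalent, with
$|Z|\le|A|\rho$ and $|Z'|\approx|A|\rho$. The image of
$\{|\omega_k|\le\kappa/4\}$ contains $B_{\kappa|A|\rho/10}$.
\item[(b)] If $t=x_{k+1}\omega_{k+1}(z)/\ell$ satisfies $|t|\le R^{1/2}\rho$,
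then
\[
f_c^{n_{k+1}}(z)=x_{k+1}+t+O\big(|t|^2/(R\rho)+\ell^{-1/2}\rho\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:F} and \eqref{eq:window}. It gives
$|Z''|\lesssim|A|\rho$ for $|\omega_k|\le\kappa/4$. Part (b) is then
Taylor's formula, with the constant and linear terms read off from
\eqref{eq:F} at stage $k+1$.
\end{proof}

We start near the Chebyshev parameter $-\beta_*$, where
$\beta_*=2^{1/(\ell-1)}$. Stage $0$ is given by $n_0=1$, $x_0=-\beta_*$,
$\sigma_0=x_0/\ell$ and $\gamma_0(\lambda)=x_0e^{\lambda/\ell}$. From
$x_k=\pm\beta_*$, the map $f$ itself is a route, with
$y=\beta_*+O(1/\ell)$ and $\partial_w\Psi(0,0)=2+o(1)$. We take
$x_{k+1}=\beta_*$, and go on until $r_k\le R^{-5}$.

At these \emph{initial stages} $\sigma_k<0$. With
$\rho^\ell=|\sigma_k|\log2$, formula \eqref{eq:F} gives
\[
f_c^{n_k+1}(\rho e^{w/\ell})=-1+2^{1-e^w}+o(1)
\quad\text{for }c\in\Delta_{k+1},\ |w|<\kappa.
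\]
For $\rho\le R^{-2}$ this is a window, with $A=-(\log2)/\rho$.

\subsection{Gates and loops}

The construction continues in \emph{generations}. A generation consists of
$T+1$ \emph{episodes}. An episode consists of at most three stages followed
by $m$ \emph{waiting stages}. By Lemma~\ref{lem:step}, $\ell\log r_k$ drops
by $(1+o(1))\log\ell$ at each stage, and so by less than $(\log\ell)^4$ in a
generation. Let $r$ be the value of $r_k$ at the start of the generation,
and put $r'=(1+1/Q)r$.

Each generation produces one window and one \emph{loop}. A loop is a route
from a point $\pm p$ which lands within relative distance $O(\ell^{-2/3})$
of $\pm p$, so it can be repeated at will. The waiting stages have
$x_k=\pm p$ and use the loop of the previous generation. We call them
\emph{loop stages}. In the first generation we use instead window stages at
radius about $r$, aimed at $r$.

The windows made before the current generation have radii ranging from about
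$r$ to about $R^{-2}$, with logarithmic gaps at most $(\log\ell)^4$. So if a
route lands at $y$ with $(1-\ell^{-1/2})r\le|y|\le2Rr$, we can make the next
stage a window stage, at such a window of radius
$\rho=|y|(1+O(\ell^{-1/2}))$. We take the window to be at least $m$ stages
old, and $\rho\ge r$. We describe this as \emph{moving to a window}. Every
episode begins by moving to a window of radius about $r$, and its last
window stage is aimed at the first waiting stage.

\smallskip
\emph{Making the gates.} The first $T$ episodes produce, in the order
$j=T,\dots,1$, a stage $k_j$ and a radius $\rho_j$. We call $f^{n_{k_j}}$
\emph{gate $j$}. The local coordinate at this gate is given by
$z=\pm\rho_je^{w/\ell}$.

For $j=T$, aim the first window at $\pm r'a_T$ and move to a window there.
This is stage $k_T$. Choose the sign so that
$\rho_T^\ell=\ell\sigma_{k_T}b_T/a_T$ is positive. By
Lemma~\ref{lem:window}(b),
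\begin{equation}\label{eq:lastgate}
f_c^{n_{k_T}}(\rho_Te^{w/\ell})=\pm r'\big(e_T(w)+O(R^{-1/2})\big)
\quad\text{for }w=O(1).
\end{equation}

For $j<T$, aim the first window at $x_{k_j}=\pm\rho_{j+1}e^{a_j/\ell}$.
Choose the sign so that $\rho_j^\ell=b_j\sigma_{k_j}$ is positive. By
\eqref{eq:F}, for $c\in\Delta_{k_j+1}$ gate $j$ acts on local coordinates by
\begin{equation}\label{eq:gate}
w\mapsto a_j+F_{k_j}(\lambda,b_je^w)=e_j(w)+O(\ell^{-1/4})
\quad\text{when }b_je^w=O(1).
\end{equation}
The route from stage $k_j$ is the composition of gates $j+1,\dots,T$. By
Lemma~\ref{lem:model}(c), the errors in \eqref{eq:gate} are amplified by at
most $e^{O(T)}$. The derivative of the route, taken from local coordinates
and divided by $r'$, has modulus $e^{O(T+\log Q)}$. So \eqref{eq:route}
holds, and the route lands at $\pm r'(s_j+O(R^{-1/2}))$. This point has
modulus between $r$ and $Rr$, and we move to a window there.

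\smallskip
\emph{The loop.} Let $f^\nu$ be the composition of all $T$ gates. In the
same way, Lemma~\ref{lem:model}(b) gives
\begin{equation}\label{eq:loop}
f_c^\nu(\rho_1e^{w/\ell})=\pm r'\big(H_0(e^w)+O(Q^{-10})\big)
\quad\text{for }e^w\in\Omega .
\end{equation}
We have $H_0(0)=1$, $H_0'(0)<0$ and $\rho_1/r'=1-1/Q+O(Q^{-2})$. So for a
real parameter in $\Delta_{k_1+2}$ there is a point
$p=\rho_1\zeta_p^{1/\ell}$, with $\zeta_p\approx1/Q$, such that
$f_c^\nu(p)=\pm p$. By Cauchy's estimate the corresponding derivative in
\eqref{eq:route} has modulus $\approx1/Q$. This is the loop which the next
generation uses.

\smallskip
\emph{Making the window.} In the last episode, aim the first window at
$R^{3/4}r$ and move to a window there. Aim that one at $\pm Rr$ and move to
a window again. Call this third stage $i$, and choose the sign so that
$\sigma_i<0$. With $\rho^\ell=\ell|\sigma_i|$, Lemma~\ref{lem:window}(b)
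gives
\[
f_c^{n_i}(\rho e^{w/\ell})=x_i\big(1-e^w+O(R^{-3/4})\big)
\quad\text{for }|w|<\kappa.
\]
This is a new window, with $|A|=R(1+o(1))$.

\smallskip
At every stage of a generation, $r_k/2\le|x_k|\le2Rr_k$. Call stage $k$
\emph{neutral} if $|x_k|/r_k=1+O(1/Q)$. Waiting stages are neutral. Since
$s_1=1+O(Q^{-10})$, so are all stages of the episode which makes gate $1$.
Hence
\begin{equation}\label{eq:neutral}
\text{all stages $k$ with $|k-k_1|\le m$ are neutral.}
\end{equation}

\subsection{Closing up}

We stop after $G$ generations. We move once more to a window made before the
last generation, aim it at $\pm r$, and call the resulting stage $k_*$. We
choose the sign so that $\sigma_{k_*}<0$. By Lemma~\ref{lem:step},
$\sigma_{k_*}$ depends on the choice of $x_{k_*}$ only through a factor
$1+o(1)$. So we can arrange that $|x_{k_*}|^\ell=(2+o(1))\ell|\sigma_{k_*}|$.

Let $n=n_{k_*}$ and $c=\gamma_{k_*}(\lambda)$, with $\lambda\in[-1/2,1/2]$.
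Rescale by the critical value $f_c^n(0)$. By Lemma~\ref{lem:window}(b),
$f_c^n$ becomes
\[
\zeta\mapsto1-2e^\lambda\zeta^\ell+o(1)\quad\text{for }|\zeta|^\ell\le100 .
\]
This map is univalent as a function of $\zeta^\ell$. It has a fixed point
$-\zeta_0<0$ with $\zeta_0^\ell=e^{-\lambda}+o(1)$. At $\lambda=-1/2$ it is
a unimodal self-map of $[-\zeta_0,\zeta_0]$ whose kneading sequence begins
with $+-+$. Let $\lambda_*<1/2$ be the first value at which $\zeta_0=1$.
There the kneading sequence is the maximal one, $+---\cdots$.

Put $I_G=\gamma_{k_*}([-1/2,\lambda_*])$ and $\beta=\zeta_0|f_c^n(0)|$. Then
$\beta\to0$ as $G\to\infty$. The statements about kneading sequences in
Proposition~\ref{prop:good} hold for $I_G$, the first by the choice of the
initial stages and the second by the intermediate value property.

\begin{lemma}\label{lem:closing}
All $c\in I_G$ are renormalisable of the same primitive type, and satisfy
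{\rm(G1)}, {\rm(G2)} and {\rm(G3)}.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:window}(a) gives (G1). The window made in the last generation
has logarithmic distance $(1+o(1))m\log\ell$ from $\beta$, and its inverse
gives (G3).

Let $r^\sharp$ be the value of $r_k$ at the first stage of the episode which
made this window. Each map $f^{n_{k+1}}$ is $f^{n_k}$ followed by a route.
Each route is $f$, a window or a sequence of gates, and these are in turn
given by earlier stages. Unfolding the definitions inductively, we see that
for $|z|\le\beta$ and $0<i<n$ the point $f^i(z)$ is within logarithmic
distance $O(1)$ of one of the following: a point $x_k$ with $k<k_*$, a window
which has been used, or a point $\pm\rho_j$ with $j\ge2$. All of these lie
outside $B_{r^\sharp}$, by a logarithmic distance of at least $m$. So
$|f^i(z)|\ge r^\sharp$. This gives (G2), and shows that the type is constant
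on $I_G$.

Let $I'$ be a symmetric periodic interval of period $n'<n$. It contains
$f^{n'}(0)$, hence $(-r^\sharp,r^\sharp)$, and hence the real part of the
last window. If $I'$ contains a window of radius $\rho$, then $n'$ divides
the time of that window, and $I'$ contains
$(-\kappa R\rho/10,\kappa R\rho/10)$. So $I'$ contains all the windows. Two
consecutive initial windows have consecutive times, whence $n'=1$.
\end{proof}

\section{Drift towards the critical point}\label{sec:drift}

Fix $c\in I_G$ and write $f=f_c$. It remains to prove (G4). Let $u$ be the
indicator function of $E$. It is invariant under rotation by $2\pi/\ell$,
and $u\le u\circ f$. Let $U(t)$ be its mean on the circle $|z|=e^{t/\ell}$,
and put
\[
N(Y)=\sup_{t\in\R}\ \frac{e^{-st/\ell}}Y\int_t^{t+Y}U(t')\,dt',\qquad
N=\max\{1,N(B)\}.
\]
These numbers are finite, because $u$ vanishes near $0$. We will show that
$N\le2$. Intervals with $e^{t/\ell}\ge R^{-101}$ contribute at most $2$ to
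the supremum, so only smaller radii matter. At those radii all waiting
stages are loop stages, and all windows have $|A|=R(1+o(1))$.

Let $\eta=e^{-15L}$ and
\[
\A_k=\{z:\ \eta\le|\omega_k(z)|<\eta|\Lambda_{k-1}|\}
=\{z:\ |\omega_{k-1}(z)|<\eta\le|\omega_k(z)|\}.
\]
These annuli are adjacent, and each has logarithmic width
$(1+o(1))\log\ell$. They cover $E\cap B_{1/2}$. The last ten of them lie in
$D(1/10)$, so the closing stages play no role in the estimates on $E$. At
all other stages $|\lambda|\le\ell^{-1/4}$, and we drop $\lambda$ from the
notation. From \eqref{eq:F} and Lemma~\ref{lem:window}(a) we get
\begin{align}
Y(z,n_k)&\gtrsim|\omega_k(z)|&&\text{if }|\omega_k(z)|\le\eta|\Lambda_{k-1}|,
\label{eq:Y1}\\
Y(z,n_{k+1})&\gtrsim\ell|\omega_k(z)|&&\text{if $k$ is a window stage and }
|\omega_k(z)|\le\kappa/4,\label{eq:Y2}
\end{align}
for $z\in E$. The corresponding images of $z$ have modulus at most $3Rr_k$
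and $5R^2r_k$.

\subsection{A rough bound}

Let $\F$ be the union of the annuli $\{\kappa/4\le|\omega_h|\le M^4\}$ over
all window stages $h$.

\begin{lemma}\label{lem:expansion}
For every $z\in E$ with $|z|\le R^{-20}$ there is $n\ge1$ such that
$|f^n(z)|\le R^4|z|$ and one of the following holds:
\begin{itemize}
\item[(i)] $Y(z,n)\gtrsim M^4$;
\item[(ii)] $Y(z,n)\gtrsim K$ and $f^n(z)\in\F$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z\in\A_k$. If $|\omega_k(z)|\ge M^4$, then \eqref{eq:Y1} gives (i).
Otherwise $f^{n_k}(z)$ is within logarithmic distance $2M^4$ of $x_k$. If
$k$ is a window stage, we stop at this point. If not, then $x_k$ is at a
gate. We apply the successive gates until we arrive at gate $T$, or until
the local coordinate exceeds $3M^4$ in modulus. In either case let
$z_*=f^{n_*}(z)$ be the point where we stop, and $w_*$ its local coordinate.
Then $|w_*|\le\ell^{o(1)}$ and $|z_*|\le3R|z|$.

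\begin{claim}
$Y(z,n_*)\ge\ell^{-o(1)}$. If $|w_*|\ge K/2$, then
$Y(z,n_*)\gtrsim\min\{|w_*|,M^4\}$.
\end{claim}

There are at most $T$ steps, and by \eqref{eq:Y1} each has Koebe radius at
least $e^{-4M^4}$. Since $TM^4=o(\log\ell)$, the first statement follows
from \eqref{eq:compose}.

For the second, let $V$ be the logarithmic disc about $z_*$ of radius
$\frac12\min\{|w_*|,M^4\}$. Consider $f^{n_k}(0)$ and the critical values
$f^{n_{k_j}}(0)$ of the gates we have used. They travel through the
subsequent gates with local coordinates $O(1)$, so they do not arrive in
$V$. Hence the successive pullbacks of $V$ omit them.

By Lemma~\ref{lem:window}(a), each gate is a function of $z^\ell$ which has
a univalent inverse on $B_{2r}$, and the resulting preimages lie in $B_{2r}$
again. So $V$ pulls back univalently to $f^{n_k}(z)$. If any gate was used,
the disc of half the radius pulls back to a set of logarithmic diameter
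$O(1)$, by Lemma~\ref{lem:thin}. So in all cases this smaller disc pulls
back into the range where $F_k$ is invertible, omitting $f^{n_k}(0)$. It
therefore pulls back univalently to $z$, which proves the claim.

If $|w_*|>3M^4$ we have (i). Otherwise $z_*$ is at a window or at gate $T$.
Either was made at a stage $h+1$, where $h$ is a window stage. We have
$|\Lambda_h|\approx\ell R^{3/4}$ in the first case, and
$|\Lambda_h|\approx\ell R/|a_T|$ in the second. In both cases
\[
R^{-2}e^{\re w_*}\le|\omega_h(z_*)|\le R^{-2/3}e^{\re w_*}.
\]
If $|\omega_h(z_*)|\le\kappa/4$, then $Y(z_*,n_{h+1})\ge\ell^{1-o(1)}$ by
\eqref{eq:Y2}, and \eqref{eq:compose} gives (i). If not, then
$\re w_*\ge K/2$, so $Y(z,n_*)\gtrsim K$. Now either $z_*\in\F$, which is
(ii), or $|\omega_h(z_*)|>M^4$. In the last case \eqref{eq:Y1} and
\eqref{eq:compose} give (i).
\end{proof}

From now on, squares are dyadic squares in a logarithmic coordinate. Any
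family of such squares with bounded sides can be replaced by its maximal
members, which are disjoint. So bounds for the mean of $u$ on squares can be
added without loss.

\begin{lemma}\label{lem:squares}
Let $K^{1/4}\le Y\le B$, and suppose that $Y(z,n)\ge Y^3$. Then $z$ lies in
a square of side at most $2Y^2/D(z,n)$ on which the mean of $u$ is at most
\[
(1+O(1/Y))\,N(Y)\,|f^n(z)|^s.
\]
Here $N(Y)$ may be restricted to intervals within $O(Y^2)$ of
$\ell\log|f^n(z)|$.
\end{lemma}

\begin{proof}
Take the square whose side $d$ satisfies $Y^2\le dD(z,n)<2Y^2$. By the Koebe
Lemma, the derivative of $f^n$ in logarithmic coordinates is constant on it
up to a factor $1+O(1/Y)$. So its image can be covered by rectangles of
width $Y$ and height $2\pi$, of total area $(1+O(1/Y))d^2D(z,n)^2$. The mean
of $u$ on such a rectangle is the mean of $U$ on its base. Now use
$u\le u\circ f^n$.
\end{proof}

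\begin{lemma}\label{lem:rough}
Every $z\in E$ with $|z|\le R^{-50}$ lies in a square of side at most $1/Q$
on which the mean of $u$ is $O(N|z|^s)$.
\end{lemma}

\begin{proof}
Define $N_\F$ as $N(K^{1/4})$, but using only intervals within distance $K$
of $\{\ell\log|z|:z\in\F\}$. Put $N'=\max\{N(M),N_\F\}$.

Apply Lemma~\ref{lem:expansion} six times in succession. By
\eqref{eq:compose}, the composition still satisfies (i) or (ii), and the
first five steps contribute a factor $\gtrsim K^5$ to its derivative. Apply
Lemma~\ref{lem:squares} with $Y=M$ or $Y=K^{1/4}$. As $R^{24s}\le2$ and
$Q=K^4$, we obtain the lemma with $N'$ in place of $N$. It remains to show
that $N'\lesssim N$.

Take an interval in the definition of $N_\F$, near the annulus of the window
stage $h$. The part belonging to $\F$ has length $O(\log M)$, and there we
use the bound just proved. On the rest, \eqref{eq:Y1} or \eqref{eq:Y2} at
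stage $h$ gives a Koebe radius $\gtrsim M^4$, and we use
Lemma~\ref{lem:squares} with $Y=M$. Therefore
\[
N_\F\lesssim1+N(M)+K^{-1/4}(\log M)\,N'.
\]

Next take an interval of length $M$. The points of $\A_k$ with
$|\omega_k|\le B^4$ occupy a length $O(L)$ of it. On the rest we use
\eqref{eq:Y1} and Lemma~\ref{lem:squares} with $Y=B$. Therefore
\[
N(M)\lesssim1+N(B)+(L/M)\,N'.
\]
Both coefficients of $N'$ are $o(1)$, so $N'\lesssim N$.
\end{proof}

\subsection{One turn of the loop}

Write $d\mu=|w|^{-2}dA(w)$. In the coordinate $\omega_k$, the annulus $\A_k$
has $\mu$--measure $2\pi\log|\Lambda_{k-1}|$. The following is the main
estimate.

\begin{proposition}\label{prop:drift}
There is an absolute constant $\alpha_0>0$ such that, for every loop stage
$k$ with $r_k\le R^{-100}$,
\[
\int_{\A_k}u\,d\mu(\omega_k)\le
N|x_k|^s\Big(2\pi\log|\Lambda_{k-1}|-\frac{\alpha_0s}{\log Q}\Big).
\]
\end{proposition}

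\begin{proof}
Let $p=|x_k|$ and $v(w)=u(pe^{w/\ell})$. Let $\zeta_p$ and $k_1$ belong to
this loop, and write $x=\re w$ and $\zeta=\zeta_pe^w$. Call a quantity
\emph{negligible} if it is $o(s/\log Q)$. For example, $\theta/\sqrt Q$,
$L\theta/\log\ell$ and $(\log\ell)/B$ are negligible.

On $\A_k$, both $F_k(\omega)/\omega$ and $F_k'(\omega)$ are $1+O(1/B)$. So
our integral is at most $(1+O(1/B))\int_Wv\,d\mu$, where $W$ is a round
annulus whose radii are $\eta$ and $\eta|\Lambda_{k-1}|$ up to factors
$1+O(1/B)$.

Cover the part of $W$ where $|w|\ge B^3$ by rectangles of width $B$ and
height $2\pi$. The density of $\mu$ is almost constant on each of them, and
$|w|/\ell=O(1/B)$. So this part contributes at most $Np^s$ times the sum of
its $\mu$--measure and a negligible error.

We divide the points of $W$ with $|w|\le B^3$ and $v(w)=1$ into three kinds.
Write $z=pe^{w/\ell}$, and note that
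\begin{equation}\label{eq:entrance}
\log|\omega_{k_1}(z)|=x-Q+O(\log Q).
\end{equation}

\emph{First kind:} $-\frac12\log\ell\le x\le Q$, $|\arg\zeta|\le\pi-2/Q$ and
$|1+\re\zeta|\ge2/Q$. We apply the loop $f^\nu$. By \eqref{eq:Y1}, the Koebe
radius is at least $\ell^{-1/2-o(1)}$ for gate $1$, and $\gtrsim1$ for gates
$2,\dots,T-1$. By \eqref{eq:Y2} it is at least $\ell^{1-o(1)}$ for gate $T$.
So $Y(z,\nu)\ge\ell^{1/3}$. Lemma~\ref{lem:squares}, with $Y=B$, gives a
square of side at most $\ell^{-1/4}$, and \eqref{eq:loop} holds throughout
this square.

On the square $|f^\nu/p|^s\le\Phi(w)$, where
\[
\Phi(w)=\begin{cases}
(1+C/Q)\,(|H_0(\zeta)|+1/Q)^s&\text{if }|w|>1,\\
1+C|w|/Q+1/B&\text{if }|w|\le1.
\end{cases}
\]
For the second line we have used the Schwarz Lemma: $\pm f^\nu/p$ is
$1+O(1/Q)$ for $|w|\le2$, and $1+O(\ell^{-2/3})$ at $w=0$. So the mean of
$v$ on the square is at most $(1+O(1/B))Np^s\Phi(w')$, for every $w'$ in the
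square.

\emph{Second kind:} $x\notin[-\frac12\log\ell,Q]$, and $z\in\A_i$ for a
neutral stage $i$ with $|\omega_i(z)|\ge B^4$. We apply $f^{n_i}$, which has
Koebe radius $\gtrsim B^4$, and $|f^{n_i}(z)|=p(1+O(1/Q))$. In this range of
$x$ we have $|H_0(\zeta)|=1+O(1/Q)$. So if the constant in $\Phi$ is large
enough, Lemma~\ref{lem:squares} gives a square of side $O(B^{-2})$ with the
same bound on the mean of $v$.

\emph{Third kind:} all remaining points. We claim that the
$2/Q$--neighbourhood of this set has negligible $\mu$--measure. We use the
fact that
\begin{equation}\label{eq:kernel}
\mathsf k(w):=\sum_{\substack{j\in\mathbb Z\\1\le|w+2\pi ij|\le B^3+1}}
|w+2\pi ij|^{-2}\lesssim\frac1{1+|x|}.
\end{equation}
There are four contributions.
\begin{itemize}
\item For $-\frac12\log\ell\le x\le Q$, the points lie within $O(1/Q)$ of
the curves $\arg\zeta=\pi$ and $\re\zeta=-1$. Modulo $2\pi i$, these curves
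have bounded length in each vertical strip of unit width. The contribution
is $O(\theta/Q)$.
\item By \eqref{eq:entrance}, the points of $\A_{k_1}$ with $x>Q$ and
$|\omega_{k_1}|<B^4$ have $x\le Q+O(\theta)$. The contribution is
$O(\theta/Q)$.
\item For $i\ne k_1$, the points of $\A_i$ with $|\omega_i|<B^4$ form a strip
of width $O(L)$ on which $|x|\gtrsim|i-k_1|\log\ell$. Since $|x|\le B^3$,
these strips contribute $O(L\theta/\log\ell)$.
\item A stage $i$ which is not neutral gives a strip of width $O(\log\ell)$
on which $|x|\gtrsim|i-k_1|\log\ell$. There are $O(1)$ such stages among any
$m$ consecutive ones, and $|i-k_1|>m$ by \eqref{eq:neutral}. They contribute
$O(\theta/m)$.
\end{itemize}
This proves the claim. By Lemma~\ref{lem:rough}, the points of the third kind
contribute $Np^s$ times a negligible quantity.

On each square of the first two kinds, the density of $\mu$ is constant up
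to a factor $1+O(1/B)$. These squares lie in a round annulus $W'$ of outer
radius $B^3+1$, which exceeds $W\cap\{|w|\le B^3\}$ by $\mu$--measure
$O(1/B)$. Adding over the maximal squares, we see that it is enough to prove
\begin{equation}\label{eq:gain}
\int_{W'}(\Phi-1)\,d\mu=\frac s{\log Q}\Big(\frac{I_0}2+o(1)\Big).
\end{equation}

The part of $W'$ where $|w|\le1$ contributes $O(1/Q+L/B)$. On the rest,
replacing $\Phi$ by $|H_0(\zeta)|^s$ changes the integral by
$O(\theta/\sqrt Q)$. Indeed, this region has $\mu$--measure $O(\theta)$, and
the subset where $|H_0|\le Q^{-1/2}$ has $\mu$--measure $O(1/Q)$, because
the only zero of $H_0$ is simple (see Appendix A).

Put $X=-\log\zeta_p=\log Q+O(1)$ and $\xi=w-X$. By periodicity, what remains
is
\[
\frac sX\int_{\C/2\pi i\mathbb Z}\frac{|H_0(e^\xi)|^s-1}s\;
X\,\mathsf k(X+\xi)\,dA(\xi).
\]
For fixed $\xi$, as $\ell\to\infty$, the first factor of the integrand tends
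to $\log|H_0(e^\xi)|$, and $X\mathsf k(X+\xi)$ tends to $1/2$. By
\eqref{eq:kernel}, the integrand is at most a constant times
\[
(1+|\re\xi|)\max\{1,|H_0(e^\xi)|\}\,\big|\log|H_0(e^\xi)|\big|
\]
in modulus. This function is integrable, since $H_0$ is holomorphic and of
modulus one at $0$ and at $\infty$. Dominated convergence gives
\eqref{eq:gain}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
Consider an interval $[t,t+B]$ with $e^{t/\ell}\le R^{-101}$. Apply
Proposition~\ref{prop:drift} to the loop stages whose annuli lie over this
interval. For these stages $|x_k|^s=e^{st/\ell}(1+O(1/B))$. The remaining
radii which meet $E$ form $O(B/(m\log\ell)+1)=O(1)$ intervals of length
$O(\log\ell)$, and there we use Lemma~\ref{lem:rough}. We obtain
\[
\frac{e^{-st/\ell}}B\int_t^{t+B}U\le
N\Big(1-\frac{\alpha_0s}{4\pi\log Q\,\log\ell}
+O\Big(\frac{\log\ell}B\Big)\Big).
\]
The last factor is at most a number $\vartheta<1$ which depends only on
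$\ell$. So $N\le\max\{2,\vartheta N\}$, and hence $N\le2$. Integrating over
$t$ gives $\area(E\cap B_r)\le3\pi r^{2+s}$.

The disc $D(10)$ is covered by $\{|\omega_{k_*}|<\eta\}$ and the last
$O(\log\ell)$ annuli $\A_k$. All these stages are neutral. On each of these
sets $f^{n_k}$ is given by \eqref{eq:F}, takes values in $B_{2\beta}$, and
maps $f^{-1}(E)$ into $E$. So the values of $\omega_k$ on this part of
$f^{-1}(E)$ form a set of area at most $C_\ell\beta^s$. Taking $\ell$--th
roots,
\[
\area(f^{-1}(E)\cap D(10))\le C_\ell\,\beta^{2+s/\ell}.
\]
Since $\beta\to0$ as $G\to\infty$, condition (G4) holds on $I_G$ for all
large $G$. The other statements were proved in
Section~\ref{sec:construction}.
\end{proof}

\section{Feigenbaum maps and conformal measures}\label{sec:proofs}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:all}]
Take $\eps$ from Proposition~\ref{prop:criterion}. Let $\mathcal M$ be the
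set of types of the intervals $I_G$, for all $G$ so large that $I_G$
consists of $\eps$--good parameters. Their periods tend to infinity, so
$\mathcal M$ is infinite.

Let $\tau_0,\tau_1,\dots$ be a sequence in $\mathcal M$. The kneading
sequence $\tau_{j+1}*\tau_{j+2}*\cdots$ is admissible and begins with $+--$.
By Proposition~\ref{prop:good}, it is the kneading sequence of the
renormalisation of some $f_{c_j}$, where $c_j$ is $\eps$--good and of type
$\tau_j$. Then $f_{c_j}$ has kneading sequence $\tau_j*\tau_{j+1}*\cdots$.
So Proposition~\ref{prop:criterion} applies, and $\J(f_{c_0})$ has positive
area.
\end{proof}

We end with the consequence for the question studied in \cite{BT}.

\begin{corollary}
For the maps of Theorem~\ref{thm:all}, normalised area on $\J$ is a
$2$--conformal measure. Almost every orbit for this measure converges to the
real postcritical Cantor set, and no invariant probability is absolutely
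continuous with respect to it.
\end{corollary}

\begin{proof}
Conformality is the change of variables formula. By a theorem of Lyubich,
see \cite[Theorem 3.9]{McM}, if the Julia set of a rational map is not the
sphere, then Lebesgue almost every orbit in it converges to the postcritical
set. By Poincar\'e recurrence, an absolutely continuous invariant
probability would be carried by that set, which lies in $\R$ and so has zero
area.
\end{proof}

\section*{Appendix A}

Here we prove Lemma~\ref{lem:model}. Let $\Theta(q)=q\sqrt{1+q^{-2}}$ on
$\C\sm[-i,i]$. This map is odd and univalent, and preserves the right half
plane. For small $t,\eps>0$ put $q_0=t\sqrt{2\eps}$ and
$\alpha=\Theta(q_0)-\eps\in(0,1)$. Define
\[
H_0(\zeta)=-1+\frac{2\eps}{\Theta(q)-\alpha}=\frac{1-V}{1+V},\qquad
q=q_0(1+\zeta),\quad V=\frac{\Theta(q)-\Theta(q_0)}\eps .
\]
Then $H_0(0)=1$, $H_0'(0)<0$ and $H_0(\infty)=-1$. The function $H_0$ has one
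simple zero. It is bounded except near two points of the slit, where its
continuation from the right has simple poles. This gives the integrability
statement.

\smallskip
\emph{The sign of $I_0$.} Let $\phi(V)=\log|(1-V)/(1+V)|$ and
$q=\sqrt{2\eps}\,y$, so that $I_0=\int\phi(V)|y-t|^{-2}dA(y)$. Fix $t$ and
let $\eps\to0$. On $\re y<0$ we have $V\to\infty$ uniformly. On $\re y>0$,
\[
V=\frac{2(y^2-t^2)}{\Theta(q)+\Theta(q_0)}\to y^2-t^2,
\]
and on bounded sets this convergence extends holomorphically across the
imaginary axis. For large $|y|$ we have $|V|\gtrsim|y|$, and so
$\phi(V)=O(1/|y|)$, uniformly in $\eps$. Hence $I_0$ tends to
\[
I(t)=\int_{\re y>0}\frac{\phi(y^2-t^2)}{|y-t|^2}\,dA(y)
=\frac14\int_\C\phi(V)\,\Big|1+\frac t{\sqrt{V+t^2}}\Big|^2\,
\frac{dA(V)}{|V|^2}.
\]

Expand the square, noting that $\phi(V)$ is $O(|V|)$ at $0$ and $O(1/|V|)$
at $\infty$. The constant term contributes nothing, because $\phi$ is odd.
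The term $t^2/|V+t^2|$ contributes $O(t^2\log(1/t))$. Therefore
\[
\lim_{t\to0}\frac{I(t)}t=\frac12\int_\C\phi(V)\,\re V^{-1/2}\,
\frac{dA(V)}{|V|^2}.
\]
The reflection $V\mapsto-\bar V$ changes the sign of $\phi$. On the right
half plane $\phi$ is negative, and $\re V^{-1/2}$ is larger there than at
the reflected point. So the limit is negative. We fix $t$, and then $\eps$,
so that $I_0<0$.

\smallskip
\emph{The exponentials.} We approximate flows by long compositions of almost
parabolic maps, a device which also appears in \cite{NS}. For
$\mu\in\{1,3\}$ let
\[
g_\mu(w)=\frac{1-\exp(\mu-\mu e^w)}\mu .
\]
Each $g_\mu$ is a composition of two real maps of the form $a+be^w$, and is
bounded on $\R$. Moreover
\[
g_3(w)=w-w^2+O(w^3),\qquad g_1(w)=w-w^3/6+O(w^4).
\]
Let $1/\delta=\lceil Q^{C_2}\rceil$, for a large absolute constant $C_2$. We
use the coordinate $v=w/\delta$. Let $n$ be least such that
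$\Gamma:=(1+\delta)^n\ge e^Q$. Starting from $v=\zeta/\Gamma$, apply in turn:
\begin{enumerate}
\item $(1+\delta)g_3$, $n$ times, followed by $v\mapsto(1-v)/q_0$;
\item $g_1$, $3\delta^{-2}$ times, followed by $v\mapsto-\alpha v$;
\item $g_3$, $\delta^{-1}$ times, followed by $v\mapsto-1-2\eps v/\alpha$.
\end{enumerate}
The result is $H(\zeta)$. We absorb each affine map into the exponential
before it, and put $b_1=\delta/\Gamma$. Then (a) holds.

To prove (b), let $\zeta\in\Omega$. By continuity we may suppose that $v$
never vanishes. As long as $|v|\le Q^3$, a single step of (1), (2) and (3)
acts, respectively, by
\begin{align*}
v^{-1}-1&\mapsto(v^{-1}-1)/(1+\delta)+O(\delta^2|v|),\\
v^{-2}&\mapsto v^{-2}+\delta^2/3+O(\delta^3|v|),\\
v^{-1}&\mapsto v^{-1}+\delta+O(\delta^2|v|).
\end{align*}
In each case the accumulated error is $O(\delta\max|v|)$.

First ignore the errors. In (1), $v^{-1}$ moves along the segment from
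$\Gamma/\zeta$ towards $1$. Both ends have modulus at least one, and their
arguments differ by at most $\pi-1/Q$, so $|v|\lesssim Q$. It ends at
$1+1/\zeta-1/\Gamma$. So, up to an error $O(Q^2e^{-Q})$, part (2) starts at
$v=1/q$.

Since $|\re q|\ge q_0/Q$, we have $|q^2+\tau|\gtrsim Q^{-2}$ for all
$\tau\ge0$. So $|v|\lesssim Q$ throughout (2). The steps are small, so the
branch of the square root is determined by continuity, and the iteration
ends at $v=1/\Theta(q)$.

In (3), $v^{-1}=\tau-\Theta(q)/\alpha$ with $0\le\tau\le1$. As
$\Theta(q)^2-\tau^2\alpha^2=q^2+(1-\tau^2\alpha^2)$, we have
$|v|\lesssim Q^2$. The iteration ends at $v=-\alpha/(\Theta(q)-\alpha)$,
which the last affine map sends to $H_0(\zeta)$.

Along these trajectories, the three ideal maps have derivatives $O(Q^C)$ in
the coordinate $v$, where $C$ is independent of $C_2$. So for large $C_2$,
induction on the steps shows that the same bounds on $|v|$ hold when the
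errors are included, and that $H-H_0=O(\delta Q^C)$. This proves (b).

For $j=1$, statement (c) is (b) at $\zeta=0$. Let $j\ge2$. The upper bounds
hold because $g_\mu$ is bounded on $\R$. For the lower bound, note that all
the maps $e_i$ are injective on $\R$, and that $a_j\notin e_j(\R)$. So $s_j$
is not in $H((0,\infty))$. By (b), applied at $0$ and at $e^Q$, this
interval contains $(-1+2Q^{-10},1-2Q^{-10})$. Since the error
$O(\delta Q^C)$ can be made smaller than $Q^{-11}$, and
$H_0(e^Q)=-1+O(e^{-Q})$, it even contains $(-1+Q^{-10},1-Q^{-10})$. This
proves (c). \qed

\section*{Appendix B}

Here we prove Lemma~\ref{lem:step}. Put $a=\partial_w\Psi(0,0)$. By
\eqref{eq:route} and Cauchy's estimates, $e^{-L}\le|a|\le e^{2L}$. For
$|\lambda|,|w|\le e^{-6L}$ the same estimates give
\[
\Psi=1+o(1),\qquad\partial_w\Psi=a(1+o(1)),\qquad
\partial_\lambda\Psi=O(\ell^{-1/2})=o(|a|).
\]
Let $\mathcal L(\lambda,\omega)=\log\Psi(\lambda,F_k(\lambda,\omega))$ on the
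bidisc of radius $e^{-6L}/3$. Then $\mathcal L(0,0)=0$, and by \eqref{eq:F}
both partial derivatives of $\mathcal L$ are $a(1+o(1))$. So
$\mathcal L(\cdot,0)$ is univalent, and its image contains the disc of
radius $e^{-7L}/4$. For $|\lambda'|<P$ we can therefore define a real
holomorphic function $\chi$ by
\[
\mathcal L(\chi(\lambda'),0)=\log(x/y)+\lambda'/\ell .
\]
We have $|\chi(0)|\le4e^L\ell^{-1/3}$ and $|\chi'|\le2e^L/\ell$, which gives
the statements on $\chi(B_1)$. Put $\gamma_{k+1}=\gamma_k\circ\chi$,
$\Lambda_k=\ell\,\partial_\omega\mathcal L(\chi(0),0)$ and
\[
F_{k+1}(\lambda',\omega')=
\ell\big(\mathcal L(\chi(\lambda'),\omega'/\Lambda_k)-\log(x/y)\big).
\]
This is defined for $|\lambda'|,|\omega'|<P$, because
$|\omega'/\Lambda_k|\le2e^{-9L}$. It represents $f_c^{n_k+\nu}$ as required.
Finally $F_{k+1}(\lambda',0)=\lambda'$, $\partial_\omega F_{k+1}(0,0)=1$, and
$|F_{k+1}|\le|\lambda'|+(1+o(1))|\omega'|\le3P$. \qed

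\end{document}
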